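\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[Mass equidistribution for theta lifts on spheres]{The mass equidistribution problem for theta lifts on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the spherical harmonic of degree $\ell$ on $S^{N-1}$ that the theta correspondence attaches to an even unimodular lattice of rank $N$ and a Hecke eigenform $f$ for ${\rm SL}_2(\Z)$. We prove unconditionally that the mass of $F$ equidistributes with a power saving as $\ell\to\infty$. For $N\geq 16$ the exact rate is $(\ell L(1,\sym^2 f))^{-1}$, and equidistribution holds in all caps of radius $r$ if and only if $r^{N-2}\ell L(1,\sym^2 f)\to\infty$.
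\end{abstract}

\maketitle

\section{Introduction}

Every Laplace eigenfunction $F$ defines a probability measure $\mu_F$ with density proportional to $|F|^2$. One would like to know whether $\mu_F$ approaches the uniform measure when the eigenvalue grows, how fast it does so, and on how small a set this can still be observed. In negative curvature the first question is the Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS}. It was answered for Hecke-Maa{\ss} forms on the modular surface in \cite{Li, So}, and for holomorphic Hecke eigenforms in \cite{HS}.

Much less is known about the other two questions. The rates in \cite{HS} and in the recent preprints \cite{E1, E2} are logarithmic, and a power saving is available only for special families such as dihedral forms \cite{Sa}. Even the Lindel\"of hypothesis leaves a gap between the radii for which equidistribution in all balls is known to hold and those for which it is known to fail \cite{Yo, Hu}.

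On a round sphere the eigenspaces are large, and they contain functions that concentrate on a great circle. On $S^2$ a random basis equidistributes \cite{Ze, Va}, and B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS} conjectured that the basis of Hecke eigenfunctions does so too. They reduced this to a subconvexity problem, and a density one version follows from \cite{BLL}. Sanchez Garza \cite{SG} asks for the smallest caps in which Hecke eigenfunctions of degree $\ell$ equidistribute. Under the Lindel\"of hypothesis he reaches the radius $\ell^{-1/3+\varepsilon}$.

The same questions arise in higher dimension, where a new kind of eigenfunction appears. Theta lifts from smaller groups take very large values at rational points, as was discovered in \cite{RS}, and this makes them the first candidates for a failure of equidistribution. On hyperbolic manifolds, such peaks obstruct equidistribution in balls much larger than a wavelength \cite{CFR}. On the positive side, Saito-Kurokawa lifts equidistribute under the Riemann hypothesis for the relevant $L$-functions \cite{JLS}, and lifts on hyperbolic $4$-manifolds have recently been treated with the help of ergodic theory \cite{FS}.

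In this paper we answer all three questions for theta lifts on spheres. Let $L\subset\R^N$ be an even unimodular lattice, so that $8\mid N$, and let $\sigma$ be the uniform probability measure on $S=S^{N-1}$. Let $\ell>0$ be even and put $k=\ell+N/2$. For a harmonic polynomial $G$, homogeneous of degree $\ell$, the series
$$\theta_G(z)=\sum_{v\in L}G(v)e\bigl(\tfrac12|v|^2z\bigr)$$
is a cusp form of weight $k$ for ${\rm SL}_2(\Z)$. The \emph{theta lift} of a Hecke cusp form $f$ of weight $k$ is its image $F$ under the adjoint of $G\mapsto\theta_G$. We will see that $F\neq0$ for large $k$. For $L=E_8$, Eichler's commutation relations show that $F$ is a Hecke eigenfunction on $S^7$. In general it is one component of a Hecke eigenfunction on a union of spheres indexed by the genus of $L$; see \cite{CL}.

\begin{theorem}\label{thm1}
Let $F$ be the theta lift of a Hecke cusp form $f$ of large weight $k$, and let $\varphi\in C^\infty(S)$. Then
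$$\int_S\varphi\,d\mu_F-\int_S\varphi\,d\sigma\ll_{L,\varphi,\varepsilon}
\begin{cases}
k^{-1/2+\varepsilon}, & N=8,\\
\bigl(kL(1,\sym^2f)\bigr)^{-1}, & N\geq16.
\end{cases}$$
For $N\geq16$ this is best possible: there is a function $\varphi$, depending only on $L$, for which the left hand side is $\asymp(kL(1,\sym^2f))^{-1}$ for all $f$ of large weight.
\end{theorem}

Let $B(x,r)$ be the cap with centre $x$ and radius $r$, and put
$$D_F(r)=\sup_{x\in S}\Bigl|\frac{\mu_F(B(x,r))}{\sigma(B(x,r))}-1\Bigr|.$$

\begin{theorem}\label{thm2}
Let $N\geq16$. Let $f$ run through any sequence of Hecke cusp forms with weight $k\to\infty$, and let $0<r\leq1$ vary with $f$. Then
$$D_F(r)\to0\quad\Longleftrightarrow\quad r^{N-2}\,k\,L(1,\sym^2f)\to\infty.$$
\end{theorem}

Since $L(1,\sym^2f)=k^{o(1)}$, the critical radius is $\ell^{-1/(N-2)+o(1)}$, far above the wavelength $\ell^{-1}$. We do not know of another family of Hecke eigenfunctions in the literature for which the critical radius has been determined. For $N\geq16$ we also identify the second order term in Theorem \ref{thm1}; see \eqref{second}.

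Two limitations should be stated. There are about $\ell/12$ theta lifts of degree $\ell$, so they form a thin part of the spectrum, and we do not prove equidistribution for the remaining Hecke eigenfunctions. Moreover, for $N=8$ we obtain a power saving, but neither the exact rate nor the critical radius.

\section{Methods and ingredients}

This section is an informal outline and is not needed for the proofs. Write $\nu=N/2-1$. The usual route to a rate of equidistribution passes through a period formula and a subconvexity bound. We use neither. Instead we write $F$ as a superposition of zonal harmonics centred at the directions of the vectors $v\in L$. The coefficients are Hecke eigenvalues of $f$, and an exact formula for the Petersson inner product allows us to stop essentially at $|v|^2\approx k$. Thus $\int\varphi F^2d\sigma$ becomes a sum over pairs $(v,w)$ of lattice vectors.

The linearly independent pairs are grouped by their Gram matrix $T$. For fixed $T$ the summand depends only on the restriction of $\varphi$ to the great circle through $v$ and $w$. If $\varphi$ is a non-constant spherical harmonic, the sum over such pairs is therefore controlled by the $T$-th Fourier coefficient of a vector-valued Siegel theta series of degree two. This is a concrete form of the seesaw principle \cite{Ku}. The point is that the Siegel theta series depends on $\varphi$, but not on $\ell$. It grows in only one direction at the cusp, and Parseval's identity shows that its coefficients cancel by a factor $k^{-\nu/2}$ on average. Taking absolute values in the sum over $T$ costs a factor $k$. The independent pairs thus contribute $O(k^{1-\nu/2+\varepsilon})$, with a polynomial dependence on the degree of $\varphi$ that we need to track.

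What remains are the collinear pairs. They give a positive combination of the mass distributions of zonal harmonics, with weights at most $k^{-1+\varepsilon}$. A zonal harmonic places mass $\asymp r$ in the cap of radius $r$ about its pole, whereas this cap has volume $\asymp r^{N-1}$. Comparing $r/k$ with $r^{N-1}$ gives the critical radius. To see that it is attained we need a rational point whose weight is not small, and this is supplied by the Hecke relation $\lambda(p)^2-\lambda(p^2)=1$, as in the amplifier of Iwaniec and Sarnak \cite{IS}.

\section{General set-up}

From now on
$$\nu=\frac N2-1,\qquad Q(v)=\frac12|v|^2,\qquad \hat v=\frac{v}{|v|}.$$
Note that $\nu\geq3$ is odd. The weight $k$ is large, and $\lambda(n)=\lambda_f(n)$ is defined by $f=\sum\lambda(n)n^{(k-1)/2}e(nz)$ and $\lambda(1)=1$. By Deligne's theorem \cite{De}, $|\lambda(n)|$ is at most the number of divisors of $n$. Implied constants may depend on $L$, on a small $\varepsilon>0$ and on a large $A>0$. Test functions are real-valued.

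Let $\cH_j$ be the space of real harmonic polynomials that are homogeneous of degree $j$. We identify them with functions on $S$. For $j\geq1$ the dimension $d_j$ is $\asymp j^{2\nu}$. Define the Gegenbauer polynomials by $\sum_jC_j(t)x^j=(1-2tx+x^2)^{-\nu}$, and put $P_j=C_j/C_j(1)$. Then $C_j(1)=\binom{j+2\nu-1}{j}$ and
\begin{equation}\label{gegen}
C_j(\cos t)=\sum_{a+b=j}\binom{a+\nu-1}{a}\binom{b+\nu-1}{b}e^{i(a-b)t}.
\end{equation}
The orthogonal projection onto $\cH_j$ has kernel $d_jP_j(x\cdot y)$. The mean of $\varphi\in\cH_j$ over the points at distance $t$ from $u\in S$ equals $P_j(\cos t)\varphi(u)$. For a smooth function $\varphi$ we write $\varphi_j$ for its component in $\cH_j$; the norms $\|\varphi_j\|_\infty$ decay faster than any power of $j$.

For $u\in S$, the measure $d_\ell P_\ell(x\cdot u)^2d\sigma(x)$ has mass one. Under this measure the distance $t$ from $x$ to $u$ has a density $p_\ell$ on $[0,\pi]$, and the classical estimates for Jacobi polynomials \cite[Theorems 7.32.2 and 8.21.13]{Sz} give
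\begin{equation}\label{dens}
p_\ell(t)\ll1,\qquad p_\ell(t)=\frac2\pi\cos^2\Bigl((\ell+\nu)t-\frac{\pi\nu}2\Bigr)+O\Bigl(\frac1{\ell\sin t}\Bigr).
\end{equation}
We define
$$\cM_\ell\varphi(u)=d_\ell\int_S\varphi(x)P_\ell(x\cdot u)^2d\sigma(x),$$
and we let $\cM\varphi(u)$ be the mean of $\varphi$ over the great circles through $u$. Both operators act on $\cH_j$ by scalars in $[-1,1]$. By \eqref{dens}, for fixed $j$ the first scalar tends to the second as $\ell\to\infty$.

The next lemma is a version of a formula of Nelson \cite{Ne}. The Petersson inner product is taken with respect to $y^{k-2}dx\,dy$.

\begin{lemma}\label{pet}
There are real numbers $W(n)$, depending on $k$, with
\begin{equation}\label{W}
W(n)\ll(1+n/k)^{-A},\qquad W(n)=1+O(n/k),
\end{equation}
such that every cusp form $g=\sum a(n)e(nz)$ of weight $k$ satisfies
\begin{equation}\label{inner}
\langle g,f\rangle=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{n\geq1}\frac{a(n)}{n^{(k-1)/2}}\lambda(n)W(n).
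\end{equation}
\end{lemma}

\textbf{Proof.} Let $\eta(t)=(2\pi t-1)e^{-\pi t}$. The Fourier transform of $u\mapsto\eta(|u|^2)$ on $\R^2$ is its negative. A planar lattice of covolume one is isometric to its dual, so Poisson summation shows that the sum of this function over the non-zero lattice points is $-\eta(0)=1$. With $h(y)=2\sum_{m\geq1}\eta(m^2/y)$ this says
$$\sum_{\gamma\in\Gamma_\infty\backslash{\rm SL}_2(\Z)}h(\Im\gamma z)=1.$$
We insert this into the inner product and unfold. This gives \eqref{inner} with
$$W(n)=\frac1{\Gamma(k-1)}\int_0^\infty h\Bigl(\frac t{4\pi n}\Bigr)e^{-t}t^{k-2}dt.$$
Clearly $h(y)\ll y^A$ for $y\leq1$. Since $\int_\R\eta(u^2)du=0$, Poisson summation gives $h(y)=1+O(1/y)$. These two estimates imply \eqref{W}.\\

In particular, for Hecke cusp forms $f,g$ of weight $k$, Rankin's formula $\langle f,f\rangle=\frac2\pi\Gamma(k)(4\pi)^{-k}L(1,\sym^2f)$ yields
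\begin{equation}\label{orth}
\sum_n\lambda_g(n)\lambda_f(n)W(n)=\delta_{f=g}\,\cN_f,\qquad\cN_f:=\frac{k-1}{2\pi^2}L(1,\sym^2f).
\end{equation}
It is well known that $\cN_f=k^{1+o(1)}$; the lower bound is due to \cite{HL}.

Put $\alpha(n)=\lambda(n)W(n)$. Applying \eqref{inner} to $g=\theta_G$ with $G\in\cH_\ell$, we see that the theta lift of $f$ is a positive multiple of
\begin{equation}\label{F}
F(x)=\sum_{0\neq v\in L}\frac{\alpha(Q(v))}{Q(v)^{\nu/2}}P_\ell(x\cdot\hat v).
\end{equation}
We use this normalization from now on. With
$$K_\varphi(x,y)=\int_S\varphi(z)P_\ell(z\cdot x)P_\ell(z\cdot y)d\sigma(z)$$
we obtain the absolutely convergent expansion
\begin{equation}\label{pairs}
d_\ell\int_S\varphi F^2d\sigma=d_\ell\sum_{v,w\neq0}\frac{\alpha(Q(v))\alpha(Q(w))}{(Q(v)Q(w))^{\nu/2}}K_\varphi(\hat v,\hat w).
\end{equation}

A collinear pair is uniquely of the form $(au,\pm a'u)$ with $u$ primitive and $a,a'\geq1$. As $P_\ell$ is even, these pairs contribute
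\begin{equation}\label{coll}
\cC(\varphi)=2\sum_{n\geq1}c(n)^2\sideset{}{^*}\sum_{Q(u)=n}\cM_\ell\varphi(\hat u),\qquad c(n)=\sum_{a\geq1}\frac{\alpha(a^2n)}{(a^2n)^{\nu/2}},
\end{equation}
where the star restricts to primitive vectors. Let $\Lambda_f(n)=\sum_a\lambda(a^2n)a^{-\nu}$. By \eqref{W} we have
\begin{equation}\label{c}
c(n)\ll n^{-\nu/2+\varepsilon}(1+n/k)^{-A},\qquad c(n)=n^{-\nu/2}\Lambda_f(n)+o(1),
\end{equation}
the latter for fixed $n$ as $k\to\infty$.

We regard any pair $(v,w)$ as an $N\times2$ matrix $M$ and write
$$T=\frac12M^\top M=\begin{pmatrix}m&b/2\\ b/2&n\end{pmatrix},\qquad m,b,n\in\Z.$$
The letter $T$ always denotes a positive semi-definite matrix of this shape. If $T>0$, then $U_M=M(2T)^{-1/2}$ has orthonormal columns, and the angle $t_T\in(0,\pi)$ between $v$ and $w$ satisfies
\begin{equation}\label{angle}
\cos t_T=\frac b{2\sqrt{mn}},\qquad\det T=mn\sin^2t_T.
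\end{equation}
Functions on the unit circle are integrated against the uniform probability measure $d\omega$, and $\|\cdot\|$ denotes their $L^2$-norm.

\section{Theta series}\label{sectheta}

Let $Z=X+iY$ lie in the Siegel upper half space of degree two, and let $\xi\in\C^2$. We write $Y[c]=c^\top Yc$. For $j\geq1$ and $\varphi\in\cH_j$ with $\|\varphi\|_\infty\leq1$ put
$$\vartheta(Z,\xi)=\sum_{M\in L^2}\varphi(M\xi)\,e\bigl(\tfrac12\tr(M^\top MZ)\bigr).$$
For $j=0$ we instead let $\vartheta$ be the degree two theta series of $L$ minus the Siegel Eisenstein series $E$ of weight $N/2$ with constant term $1$; it does not depend on $\xi$. Since $M\mapsto\varphi(M\xi)$ is pluriharmonic, we have in both cases
\begin{equation}\label{trafo}
\vartheta(\gamma Z,\xi)=\det(CZ+D)^{N/2}\vartheta\bigl(Z,(CZ+D)^\top\xi\bigr)
\end{equation}
for $\gamma=\left(\begin{smallmatrix}*&*\\ C&D\end{smallmatrix}\right)\in{\rm Sp}_4(\Z)$; see \cite{Fr}.

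Write $\vartheta(Z,\xi)=\sum_Ta_T(\xi)e(\tr TZ)$, so that $a_0=0$. For $T>0$ define a function on the unit circle by $B_T(\omega)=a_T((2T)^{-1/2}\omega)$. For $j\geq1$ this is the Weyl sum
\begin{equation}\label{weyl}
B_T(\omega)=\sum_{M^\top M=2T}\varphi(U_M\omega).
\end{equation}
We put $J=\max(j,1)$, $\fm_0=1$, and $\fm_j=(j/2\pi e)^{j/2}=\max_{s\geq0}s^{j/2}e^{-\pi s}$ for $j\geq1$.

By \eqref{trafo} the function
$$|\vartheta|(Z)=(\det Y)^{N/4}\max\bigl\{|\vartheta(Z,Y^{1/2}\xi)|:\xi\in\C^2,\ |\xi|=1\bigr\}$$
is invariant under ${\rm Sp}_4(\Z)$. So is the height
$$\hgt(Z)=\max_{0\neq(c,d)\in\Z^2\times\Z^2}\bigl(Y[c]+Y^{-1}[Xc+d]\bigr)^{-1}.$$
Majorizing theta series by such heights is a familiar device in lattice point problems, cf.\ \cite{BGHM}. We need a version that is uniform in $j$.

\begin{lemma}\label{sup}
For $j\geq0$ we have
\begin{equation}\label{supbound}
|\vartheta|(Z)\ll\fm_j\bigl(J^{N/2}\hgt(Z)^{N/4}+J^N\bigr).
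\end{equation}
For $j,n\geq1$ and every $\varphi\in\cH_j$ we have
\begin{equation}\label{shell}
\sideset{}{^*}\sum_{Q(u)=n}\varphi(\hat u)\ll(nj)^{N/4}\|\varphi\|_\infty.
\end{equation}
\end{lemma}

\textbf{Proof.} We may take $Z$ in Siegel's fundamental domain. The diagonal entries of $Y$ then satisfy $\sqrt3/2\leq y_1\leq y_2$, and $Y\geq\frac12{\rm diag}(y_1,y_2)$. Choosing $c=0$ and $d=(0,1)^\top$ shows that $y_2\ll\hgt(Z)$. For $j=0$ the Fourier expansion gives $\vartheta\ll e^{-y_1}$, because the constant term vanishes, and \eqref{supbound} follows.

Let $j\geq1$. We claim that for $|\xi|=1$ and $s=\tr(M^\top MY)$,
\begin{equation}\label{lie}
|\varphi(MY^{1/2}\xi)|\leq s^{j/2}.
\end{equation}
Choose orthonormal coordinates $x_1,x_2$ on a plane containing the columns of $MY^{1/2}$. On this plane $\varphi=q(x_1+ix_2,x_1-ix_2)$ with $q$ homogeneous of degree $j$. By homogeneity $|q|\leq1$ on the unit torus, so the maximum principle gives $|q(z_1,z_2)|\leq\max(|z_1|,|z_2|)^j$. For the complex vector $MY^{1/2}\xi$ the Cauchy-Schwarz inequality gives $|x_1\pm ix_2|\leq\sqrt s$. This proves \eqref{lie}.

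Next we note that
\begin{equation}\label{gauss}
s^{j/2}e^{-\pi s}\leq2\fm_je^{-\pi s/(2j)},\qquad\sum_{0\neq v\in L}e^{-t|v|^2}\ll t^{-N/2}\quad(t>0).
\end{equation}
For $M=(v,w)$ we have $s\geq\frac12(y_1|v|^2+y_2|w|^2)$, and $M=0$ does not contribute. Hence
$$|\vartheta|(Z)\ll\fm_j(y_1y_2)^{N/4}\Bigl(\Bigl(\frac j{y_1}\Bigr)^{N/2}+\Bigl(\frac{j^2}{y_1y_2}\Bigr)^{N/2}\Bigr)\ll\fm_j\bigl(j^{N/2}y_2^{N/4}+j^N\bigr).$$
This proves \eqref{supbound}.

For \eqref{shell} we may assume $\|\varphi\|_\infty\leq1$. By \eqref{gauss} the invariant function $y^{N/4+j/2}|\theta_\varphi(z)|$ is $O(\fm_jj^{N/2})$ for $y\geq\sqrt3/2$, and hence everywhere. Computing the $n$-th Fourier coefficient at the height $y=j/(4\pi n)$, we obtain
$$\fm_j\Bigl(\frac jn\Bigr)^{N/4}\Bigl|\sum_{Q(v)=n}\varphi(\hat v)\Bigr|\ll\fm_jj^{N/2}.$$
M\"obius inversion removes the imprimitive vectors.

\begin{lemma}\label{mean}
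For $j\geq0$ and $R\geq2$ we have
$$\sum_{T>0,\ \tr T\leq R}\frac{\|B_T\|^2}{(\det T)^\nu}\ll J^{2N-\nu+1}R^{\nu+1}\log(JR).$$
\end{lemma}

\textbf{Proof.} Let $g=(\xi,\xi')\in{\rm GL}_2(\R)$ and $Y=gg^\top$, so that $Y^{-1}[\xi]=1$. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_T|a_T(\xi)|^2e^{-4\pi\tr TY}\leq(\det Y)^{-N/2}\int|\vartheta|(X+iY)^2dX,
\end{equation}
where $X$ runs over the real symmetric matrices modulo the integral ones. If $T>0$ and $(\zeta,\zeta')=(2T)^{1/2}g$, the $T$-th term on the left equals
$$|\zeta|^{2j}e^{-2\pi(|\zeta|^2+|\zeta'|^2)}|B_T(\zeta/|\zeta|)|^2.$$
Consider the rotation invariant set
$$\Omega=\Bigl\{(\zeta,\zeta'):\frac J{2\pi}\leq|\zeta|^2\leq\frac J{2\pi}+1,\ |\zeta'|\leq1,\ |\det(\zeta,\zeta')|\geq\frac{|\zeta|}2\Bigr\}.$$
Its Lebesgue measure is $\asymp1$, and on $\Omega$ the factor in front of $|B_T|^2$ is $\gg\fm_j^2$. Let $dg=|\det g|^{-2}d\xi\,d\xi'$ be the Haar measure. Integrating the $T$-th term against $|\det g|^{2\nu}dg$ over $(2T)^{-1/2}\Omega$ therefore gives
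\begin{equation}\label{lowerT}
\gg\fm_j^2J^{\nu-1}(\det T)^{-\nu}\|B_T\|^2.
\end{equation}

On $\Omega$ the eigenvalues of $\zeta\zeta^\top+\zeta'\zeta'^\top$ are $\gg1$ and $\ll J$. Hence $T^{-1}\ll Y\ll JT^{-1}$ as quadratic forms. If $\tr T\leq R$, the eigenvalues of $T$ lie in $[1/(4R),R]$. Thus all the sets $(2T)^{-1/2}\Omega$ in question lie in a region where the eigenvalues $y'\leq y$ of $Y$ satisfy
\begin{equation}\label{region}
R^{-1}\ll y'\leq y\ll JR,\qquad\text{and}\qquad Y^{-1}[d]\gg J^{-1}\ \text{ for all }0\neq d\in\Z^2.
\end{equation}

We estimate the right hand side of \eqref{parseval} in this region. For $0\neq c\in\Z^2$ the map $X\mapsto Xc$ is a surjective homomorphism onto $\R^2/\Z^2$, so
\begin{align*}
\int\sum_{d\in\Z^2}\bigl(Y[c]+Y^{-1}[Xc+d]\bigr)^{-N/2}dX&=\int_{\R^2}\bigl(Y[c]+Y^{-1}[u]\bigr)^{-N/2}du\\
&=\frac\pi\nu(\det Y)^{1/2}Y[c]^{-\nu}.
\end{align*}
We sum over $c\neq0$ and treat $c=0$ by \eqref{region}, getting
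$$\int\hgt(X+iY)^{N/2}dX\ll J^{N/2}+(yy')^{1/2}y'^{-\nu}.$$
By \eqref{supbound} the integral in \eqref{parseval} is $\ll\fm_j^2J^{2N}(1+(yy')^{1/2}y'^{-\nu})$.

The image of $dg$ in the variables $y,y'$ is a constant multiple of $(y-y')(yy')^{-3/2}dy\,dy'$, and $\nu-N/2=-1$. Integrating \eqref{parseval} against $|\det g|^{2\nu}dg$ over the region \eqref{region} thus gives
$$\ll\fm_j^2J^{2N}\iint\bigl(y^{-3/2}y'^{-5/2}+y^{-1}y'^{-\nu-2}\bigr)dy\,dy'\ll\fm_j^2J^{2N}R^{\nu+1}\log(JR).$$
Comparison with \eqref{lowerT} completes the proof.

\section{A lemma on great circles}

We need to know that $K_\varphi$ is small away from the diagonal, uniformly in the degree of $\varphi$. A mean square estimate is enough, and it requires no asymptotic analysis.

\begin{lemma}\label{kernel}
Let $j\geq0$. For each $T>0$ there is a function $\psi_T$ on the unit circle, depending also on $j$ and $\ell$, such that
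\begin{equation}\label{circle}
K_\varphi(\hat v,\hat w)=\int\varphi(U_M\omega)\psi_T(\omega)d\omega
\end{equation}
for all $\varphi\in\cH_j$ and all real $M=(v,w)$ with $M^\top M=2T$. For fixed diagonal entries $m,n$ of $T$ we have
\begin{equation}\label{sample}
\sum_{b^2<4mn}\|\psi_T\|^2\sin^{2\nu}t_T\ll J^\nu d_\ell^{-3}(\ell+m+n).
\end{equation}
\end{lemma}

\textbf{Proof.} Fix one such $M$, and use coordinates $(x_1,x_2,x')\in\R^2\times\R^{N-2}$ in which $v,w$ span the plane $x'=0$. The functional $\varphi\mapsto K_\varphi(\hat v,\hat w)$ is invariant under ${\rm O}(N-2)$. An invariant polynomial has the form $\sum_iq_i(x_1,x_2)|x'|^{2i}$. If it is harmonic, then $q_{i+1}$ is a multiple of the Laplacian of $q_i$, so it is determined by $q_0$. Averaging over ${\rm O}(N-2)$, we see that the functional annihilates every $\varphi\in\cH_j$ that vanishes on the plane. It therefore has the form \eqref{circle}, where $\psi_T$ is the restriction to the circle of a real binary form of degree $j$. By rotation, \eqref{circle} holds for all $M$ with the same $T$.

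Now fix $\varphi\in\cH_j$ of $L^2$-norm one, and let $V(t)$ be the mean of $K_\varphi(x,y)^2$ over the pairs of points at distance $t$. We square \eqref{circle} and average over the rotations of $M$. This gives
$$V(t_T)=\iint P_j(\omega\cdot\omega')\psi_T(\omega)\psi_T(\omega')d\omega\,d\omega'.$$
The frequencies of $\psi_T$ are among those in \eqref{gegen}, and each of the corresponding Fourier coefficients of $P_j(\cos t)$ is $\gg J^{\nu-1}/J^{2\nu-1}=J^{-\nu}$. Therefore
\begin{equation}\label{psiV}
\|\psi_T\|^2\ll J^\nu V(t_T).
\end{equation}

Let $\Pi$ be the projection onto $\cH_\ell$. Then $d_\ell^2K_\varphi$ is the kernel of $\Pi\varphi\Pi$, whose squared Hilbert-Schmidt norm is at most that of $\varphi\Pi$, namely $d_\ell$. Hence $q(t)=V(t)\sin^{2\nu}t$ satisfies
$$\int_0^\pi q(t)dt\ll\iint K_\varphi^2\,d\sigma\,d\sigma\leq d_\ell^{-3}.$$
Moreover $q$ is an even non-negative trigonometric polynomial of degree at most $2\ell+2\nu$. By \eqref{angle}, the points $t_T$ with fixed $m,n$ are $(m+n)^{-1}$-separated. The usual large sieve argument, with Bernstein's inequality in $L^1$, gives
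$$\sum_bq(t_T)\ll(m+n)\int_0^\pi q(t)dt+\int_0^\pi|q'(t)|dt\ll(m+n+\ell)d_\ell^{-3}.$$
Together with \eqref{psiV} this proves \eqref{sample}.

\section{Reduction to collinear pairs}

We combine the last two sections.

\begin{lemma}\label{off}
Let $j\geq0$, and let $B_T$ be as in Section \ref{sectheta}. Then
$$d_\ell\sum_{T>0}\frac{|\alpha(m)\alpha(n)|}{(mn)^{\nu/2}}\|B_T\|\,\|\psi_T\|\ll J^{N+1}k^{2-\nu/2+\varepsilon}.$$
\end{lemma}

\textbf{Proof.} Split the sum into the range $\tr T\leq k$, for which we put $R=k$, and the ranges $R/2<\tr T\leq R$ with $R=2k,4k,\ldots$. In each range \eqref{W} gives
$$\sum_{m,n}\alpha(m)^2\alpha(n)^2\ll R^{2+\varepsilon}(R/k)^{-2A}.$$
By \eqref{angle} we have $(mn)^{-\nu/2}=(\det T)^{-\nu/2}\sin^\nu t_T$. The Cauchy-Schwarz inequality, \eqref{sample} and Lemma \ref{mean} bound the contribution of the range by
$$\ll d_\ell\bigl(R^{2+\varepsilon}(R/k)^{-2A}\,J^\nu d_\ell^{-3}R\bigr)^{1/2}\bigl(J^{2N-\nu+1}R^{\nu+1}\log(JR)\bigr)^{1/2}.$$
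Since $d_\ell\asymp k^{2\nu}$, this is $\ll J^{N+1}k^{-\nu}R^{2+\nu/2+\varepsilon}(R/k)^{-A}$. It remains to sum over $R$.\\

For $j\geq1$, equations \eqref{weyl} and \eqref{circle} show that the pairs with given $T>0$ satisfy $\sum K_\varphi(\hat v,\hat w)=\int B_T\psi_T\,d\omega$. Thus Lemma \ref{off} bounds the contribution of all independent pairs to \eqref{pairs}. Summing over $j$, we obtain the following.

\begin{cor}\label{comp}
If $\varphi\in C^\infty(S)$ has mean zero, then
$$d_\ell\int_S\varphi F^2d\sigma=\cC(\varphi)+O\Bigl(k^{2-\nu/2+\varepsilon}\sum_{j\geq1}j^{N+1}\|\varphi_j\|_\infty\Bigr).$$
\end{cor}

For constant $\varphi$ the independent pairs contribute to the main term. The next lemma is an asymptotic form of the Rallis inner product formula.

\begin{lemma}\label{norm}
We have
$$d_\ell\int_SF^2d\sigma=\kappa_f\cN_f+O(k^{1/2+\varepsilon}),\qquad\kappa_f:=\frac{4L(\nu,\sym^2f)}{\zeta(-\nu)\zeta(2\nu)}\asymp1.$$
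\end{lemma}

\textbf{Proof.} The estimate $\kappa_f\asymp1$ follows from the Euler product and Deligne's bound; note that $\zeta(-\nu)>0$. We take $\varphi=1$ in \eqref{pairs}, so that $d_\ell K_\varphi(x,y)=P_\ell(x\cdot y)$. The number of pairs with given $T$ is $a_E(T)+a_T$, where $a_E(T)$ is the Fourier coefficient of $E$ and $a_T$ belongs to the case $j=0$ of Section \ref{sectheta}.

By Lemma \ref{off}, the numbers $a_T$ with $T>0$ contribute $O(k^{2-\nu/2+\varepsilon})$. A singular $T$ with non-zero diagonal has $(m,b,n)=h(a^2,\pm2aa',a'^2)$ with $(a,a')=1$. Then $a_T$ is the $h$-th coefficient of a fixed elliptic cusp form of weight $N/2$, so $a_T\ll h^{N/4}$. These terms contribute
$$\ll\sum_{h,a,a'}(haa')^{-\nu+\varepsilon}h^{N/4}(1+h/k)^{-A}\ll k^{2\varepsilon}.$$

It remains to evaluate $\sum_{m,n}\alpha(m)\alpha(n)G(m,n)$, where
$$G(m,n)=(mn)^{-\nu/2}\sum_{b^2\leq4mn}a_E(T)P_\ell\Bigl(\frac b{2\sqrt{mn}}\Bigr).$$
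We use two classical results involving Cohen's numbers $H(\nu,\cdot)$. First, for $T\neq0$ we have \cite[\S6]{EZ}
\begin{equation}\label{maass}
a_E(T)=\frac2{\zeta(-\nu)\zeta(1-2\nu)}\sum_{d\mid(m,b,n)}d^\nu H\Bigl(\nu,\frac{4mn-b^2}{d^2}\Bigr).
\end{equation}
Second, by results of Cohen and Zagier \cite[Theorem 2]{Za}, the series
$$\Phi(z)=\sum_{n\geq1}\ \sum_{b^2\leq4n}n^{\ell/2}C_\ell\Bigl(\frac b{2\sqrt n}\Bigr)H(\nu,4n-b^2)e(nz)$$
is a cusp form of weight $k$, and every normalized Hecke cusp form $g$ of weight $k$ satisfies
$$\langle\Phi,g\rangle=-\frac{(k+\nu-2)!\,(k-2)!}{\ell!\ 4^{k+\nu-2}\pi^{k+2\nu-1}}L(\nu,\sym^2g).$$

Now $C_\ell(1)=(k+\nu-2)!/(\ell!\,\Gamma(2\nu))$ and $\zeta(1-2\nu)=-2(2\pi)^{-2\nu}\Gamma(2\nu)\zeta(2\nu)$. It follows that the cusp form
$$\sum_nG(1,n)n^{(k-1)/2}e(nz)=\frac{2\Phi(z)}{\zeta(-\nu)\zeta(1-2\nu)C_\ell(1)}$$
has inner product $\kappa_g\Gamma(k-1)(4\pi)^{1-k}=\kappa_g\langle g,g\rangle/\cN_g$ with $g$. Hence $G(1,n)=\sum_g\kappa_g\lambda_g(n)/\cN_g$. By \eqref{maass} and the Hecke relations,
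$$G(m,n)=\sum_{d\mid(m,n)}G\Bigl(1,\frac{mn}{d^2}\Bigr)=\sum_g\frac{\kappa_g}{\cN_g}\lambda_g(m)\lambda_g(n).$$
Finally \eqref{orth} gives $\sum_{m,n}\alpha(m)\alpha(n)G(m,n)=\kappa_f\cN_f$.\\

We can now prove the upper bounds in Theorem \ref{thm1}. We may assume that $\varphi$ has mean zero. By \eqref{coll}, \eqref{c} and \eqref{shell},
\begin{equation}\label{major}
\cC(\varphi)\ll\sum_{n\geq1}n^{-\nu+N/4+\varepsilon}(1+n/k)^{-A}\sum_{j\geq1}j^{N/4}\|\varphi_j\|_\infty.
\end{equation}
This is $O_\varphi(k^{2\varepsilon})$ if $N=8$, and $O_\varphi(1)$ if $N\geq16$. The error in Corollary \ref{comp} is $O_\varphi(k^{1/2+\varepsilon})$ and $O_\varphi(k^{-3/2+\varepsilon})$, respectively. Dividing by the norm in Lemma \ref{norm}, we obtain both bounds.

For $N\geq16$ the majorant \eqref{major} converges without the factor $(1+n/k)^{-A}$, so we may pass to the limit in \eqref{coll} term by term. For smooth $\varphi$ of mean zero this gives
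\begin{equation}\label{second}
\kappa_f\cN_f\int_S\varphi\,d\mu_F=2\sum_{n\geq1}\frac{\Lambda_f(n)^2}{n^\nu}\sideset{}{^*}\sum_{Q(u)=n}\cM\varphi(\hat u)+o_\varphi(1).
\end{equation}

\section{Analysis near rational points}

In this section $N\geq16$, so that $2\nu\geq14$. A \emph{bump} of radius $\rho\leq1$ at $x_0$ is a non-negative smooth function $\varphi$ of integral one that depends only on the distance to $x_0$, is supported in $B(x_0,2\rho)$, and satisfies
$$\|\Delta^i\varphi\|_\infty\ll_i\rho^{1-N-2i}\qquad(i\geq0)$$
for the Laplacian $\Delta$. Implied constants below may depend on the ones in this definition. Integrating by parts against the kernel $d_jP_j$, we see that a bump satisfies
\begin{equation}\label{bump}
\|\varphi_j\|_\infty\ll j^{2\nu}(1+j\rho)^{-A}\qquad(j\geq1).
\end{equation}

\begin{lemma}\label{diag}
Let $\varphi$ be a bump of radius $\rho$, and put
$$\cC^+(\varphi)=2\sum_{n\leq\rho^{-6}}c(n)^2\sideset{}{^*}\sum_{Q(u)=n}\cM_\ell\varphi(\hat u).$$
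Then $\cC(\varphi-1)=\cC^+(\varphi)+O(\rho^{-10})$ and $0\leq\cC^+(\varphi)\ll\rho^{-2\nu}$, uniformly in the centre $x_0$.
\end{lemma}

\textbf{Proof.} By \eqref{c}, \eqref{shell} and \eqref{bump}, the terms $n>\rho^{-6}$ of $\cC(\varphi-1)$ contribute
$$\ll\sum_{n>\rho^{-6}}n^{1-N/4+\varepsilon}\cdot\rho^{1-5N/4}\ll\rho^{N/4-11-6\varepsilon}\ll\rho^{-10}.$$
The points $\hat u$ with $Q(u)=n$ are $n^{-1/2}$-separated. Hence a cap of radius $t$ contains $O(1+(t\sqrt n)^{N-1})$ of them, and there are $O(n^{\nu+1/2})$ in all. The constant function therefore contributes
$$\ll\sum_{n\leq\rho^{-6}}n^{1/2+\varepsilon}\ll\rho^{-10}$$
to the remaining terms. This proves the first assertion.

Let $t$ be the distance from $\hat u$ to $\{\pm x_0\}$. The first bound in \eqref{dens} says that $d_\ell P_\ell(\cos t')^2\ll\sin^{-2\nu}t'$. Since $2\nu=N-2$, it follows that
$$0\leq\cM_\ell\varphi(\hat u)\ll(\rho+t)^{-2\nu}.$$
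Summing over dyadic ranges of $\rho+t$, we find that the inner sum in $\cC^+(\varphi)$ is $O(\rho^{-2\nu}+n^{\nu+1/2})$. By \eqref{c} we conclude that $\cC^+(\varphi)\ll\rho^{-2\nu}+\rho^{-10}\ll\rho^{-2\nu}$.

\begin{lemma}\label{large}
There are two primitive vectors $u_1,u_2\in L$ such that for every $f$ of large weight, $|c(Q(u_i))|\gg1$ for at least one $i$.
\end{lemma}

\textbf{Proof.} The number of $v\in L$ with $Q(v)=n$ is $2\zeta(-\nu)^{-1}\sum_{d\mid n}d^\nu+O(n^{N/4})$. So for a sufficiently large fixed prime $p$ there are primitive vectors with $Q(u_1)=p$ and $Q(u_2)=p^2$. By multiplicativity,
$$\Lambda_f(p^i)=\bigl(\lambda(p^i)+O(p^{-\nu})\bigr)\prod_{q\neq p}(1-q^{-2\nu})L_q(\nu,\sym^2f),\qquad i=1,2.$$
The product over the primes $q$ is $\asymp1$. As $\lambda(p)^2-\lambda(p^2)=1$, one of $|\lambda(p)|$, $|\lambda(p^2)|$ is at least $1/2$. The claim follows from \eqref{c}.\\

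Let $i$ be as in the lemma, and fix $\beta>0$. Let $\varphi$ be a bump of radius $\rho$ at $\hat u_i$ that is $\gg\rho^{1-N}$ on $B(\hat u_i,\beta\rho)$. If $\rho$ is small and $\rho\ell$ is large, then \eqref{dens} gives
$$\cM_\ell\varphi(\hat u_i)\gg\rho^{1-N}\int_0^{\beta\rho}p_\ell(t)dt\gg_\beta\rho^{-2\nu}.$$
All terms of $\cC^+(\varphi)$ are non-negative, and therefore
\begin{equation}\label{peak}
\cC^+(\varphi)\gg_\beta\rho^{-2\nu}.
\end{equation}

To finish the proof of Theorem \ref{thm1}, let $\varphi$ be the sum of two such bumps at $\hat u_1$ and $\hat u_2$, with $\beta=1$ and a sufficiently small fixed $\rho$. One of them satisfies \eqref{peak}, so Lemma \ref{diag} gives $\cC(\varphi-2)\asymp1$. By Corollary \ref{comp} and Lemma \ref{norm} we obtain $\int\varphi\,d\mu_F-\int\varphi\,d\sigma\asymp\cN_f^{-1}$, as claimed.

We turn to Theorem \ref{thm2}. Put
$$r_f=\cN_f^{-1/(2\nu)}=k^{-1/(N-2)+o(1)}.$$
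We have to show that $D_F(r)\to0$ if and only if $r/r_f\to\infty$. Let $\varphi$ be a bump of radius $\rho\geq r_f$. By \eqref{bump}, the error in Corollary \ref{comp} for $\varphi-1$ is
$$\ll k^{2-\nu/2+\varepsilon}\rho^{-2N}\ll\rho^{-2\nu}\,k^{2-\frac\nu2+\frac{N+2}{N-2}+2\varepsilon}\ll\rho^{-2\nu}k^{-1/5},$$
because $2-\frac\nu2+\frac{N+2}{N-2}\leq-\frac3{14}$. Lemmas \ref{norm} and \ref{diag} now give
\begin{equation}\label{final}
\int_S\varphi\,d\mu_F-1=\frac{\cC^+(\varphi)+O(\rho^{-10}+\rho^{-2\nu}k^{-1/5})}{(1+o(1))\kappa_f\cN_f}\ll\Bigl(\frac{r_f}\rho\Bigr)^{2\nu}.
\end{equation}

Suppose first that $r/r_f\to\infty$, and fix a small $\delta>0$. The characteristic function of $B(x,r)$ lies between two smooth radial functions that equal $1$ on $B(x,(1-\delta)r)$ and vanish outside $B(x,(1+\delta)r)$. We can choose them so that their integrals are $(1+O(\delta))\sigma(B(x,r))$, and so that after normalization they are bumps of radius $r$, with constants depending on $\delta$. By \eqref{final},
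$$D_F(r)\leq O(\delta)+O_\delta\bigl((r_f/r)^{2\nu}\bigr).$$
Hence $D_F(r)\to0$.

Conversely, suppose that $r\leq Cr_f$ along a subsequence. Let $i$ be as in Lemma \ref{large}, put $\rho=(C+1)r_f$, and let $\varphi$ be a bump of radius $\rho$ at $\hat u_i$ that is $\gg\rho^{1-N}$ on $B(\hat u_i,\rho)$. Let $\tilde\varphi(x)$ be the mean of $\varphi$ over $B(x,r)$. Averaging commutes with $\Delta$, so $\tilde\varphi$ is a bump of radius $2\rho$ at $\hat u_i$, and it is $\gg\rho^{1-N}$ on $B(\hat u_i,r_f)$. From \eqref{peak} and \eqref{final} we obtain
$$\int_S\tilde\varphi\,d\mu_F-1\gg_C1.$$
On the other hand, Fubini's theorem gives
$$\int_S\tilde\varphi\,d\mu_F=\int_S\varphi(y)\frac{\mu_F(B(y,r))}{\sigma(B(y,r))}d\sigma(y)\leq1+D_F(r).$$
Thus $D_F(r)\gg_C1$ along the subsequence, and Theorem \ref{thm2} is proved.

\begin{thebibliography}{BGHM}

\bibitem[BGHM]{BGHM} P. Buterus, F. G\"otze, T. Hille, G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022).

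\bibitem[BLL]{BLL} S. Brooks, E. Le Masson, E. Lindenstrauss, \emph{Quantum ergodicity and averaging operators on the sphere}, Int. Math. Res. Not. (2016).

\bibitem[BSS]{BSS} S. B\"ocherer, P. Sarnak, R. Schulze-Pillot, \emph{Arithmetic and equidistribution of measures on the sphere}, Comm. Math. Phys. \textbf{242} (2003).

\bibitem[CFR]{CFR} D. Chatzakos, R. Frot, N. Raulf, \emph{Quantum ergodicity for shrinking balls in arithmetic hyperbolic manifolds}, preprint (2020).

\bibitem[CL]{CL} G. Chenevier, J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974).

\bibitem[E1]{E1} \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.

\bibitem[E2]{E2} \emph{Effective quantum unique ergodicity for Hecke-Maass cusp forms}, arXiv:2612.24668.

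\bibitem[EZ]{EZ} M. Eichler, D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

\bibitem[FS]{FS} A. de Faveri, Z. Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.

\bibitem[Fr]{Fr} E. Freitag, \emph{Singular modular forms and theta relations}, Lecture Notes in Math. \textbf{1487}, Springer, 1991.

\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. \textbf{140} (1994).

\bibitem[HS]{HS} R. Holowinsky, K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010).

\bibitem[Hu]{Hu} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. \textbf{371} (2018).

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995).

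\bibitem[JLS]{JLS} J. J\"a\"asaari, S. Lester, A. Saha, \emph{Mass equidistribution for Saito-Kurokawa lifts}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[Ku]{Ku} S. Kudla, \emph{Seesaw dual reductive pairs}, in: Automorphic forms of several variables (Katata, 1983), Birkh\"auser, 1984.

\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006).

\bibitem[Ne]{Ne} P. Nelson, \emph{Evaluating modular forms on Shimura curves}, Math. Comp. \textbf{84} (2015).

\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem[SG]{SG} M. Sanchez Garza, \emph{Equidistribution in shrinking sets for arithmetic spherical harmonics}, arXiv:2603.00790.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Estimates for Rankin-Selberg $L$-functions and quantum unique ergodicity}, J. Funct. Anal. \textbf{184} (2001).

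\bibitem[So]{So} K. Soundararajan, \emph{Quantum unique ergodicity for ${\rm SL}_2(\Z)\backslash\mathbb{H}$}, Ann. of Math. \textbf{172} (2010).

\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem[Va]{Va} J. VanderKam, \emph{$L^\infty$ norms and quantum ergodicity on the sphere}, Int. Math. Res. Not. (1997).

\bibitem[Yo]{Yo} M. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. \textbf{286} (2016).

\bibitem[Za]{Za} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, in: Modular functions of one variable VI, Lecture Notes in Math. \textbf{627}, Springer, 1977.

\bibitem[Ze]{Ze} S. Zelditch, \emph{Quantum ergodicity on the sphere}, Comm. Math. Phys. \textbf{146} (1992).

\end{thebibliography}

\end{document}
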